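\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=red]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\Han}{\mathrm{Han}}
\newcommand{\rec}{\mathrm{rec}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\RE}{Re}

\begin{document}

\title[A counterexample for iterated commutators]
{A Counterexample to the Lower Bound for Iterated Commutators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A theorem stated by Dalenc and Petermichl asserts that iterated
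commutators with suitable families of smooth homogeneous Fourier
multipliers characterize product $\BMO$. We show that its lower bound is
false whenever there are at least two parameters, in all dimensions and
for all finite families, including the Hilbert and Riesz transforms. The
counterexample is an explicit trigonometric polynomial. It also shows that
Nehari's theorem and the weak factorization of $H^1$ fail on the bidisk. We
give a short proof of the lower bound with rectangular $\BMO$ in place of
product $\BMO$. In particular, the theorem is true exactly when there is
one parameter.
\end{abstract}

\maketitle

\section{Introduction}

By Nehari's theorem \cite{Ne}, every bounded Hankel form on the Hardy space
of the disk has a bounded symbol. In real variable terms, the commutator of
the Hilbert transform with multiplication by $b$ has norm comparable to
$\|b\|_{\BMO}$. Coifman, Rochberg and Weiss \cite{CRW} obtained the same
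comparison for the Riesz transforms. Janson \cite{Ja} and Uchiyama \cite{U}
showed that one nonzero smooth homogeneous kernel is enough.

In several parameters there is more than one candidate for $\BMO$. The dual
of $H^1$ is the product space of Chang and Fefferman \cite{CF1,CF2}, and
Carleson's example \cite{C} shows that it is smaller than the space defined
by oscillation over rectangles. Ferguson and Sadosky \cite{FS} placed the
norm of the iterated Hilbert commutator between these two norms. Its
equivalence with the product $\BMO$ norm was stated by Ferguson and Lacey
\cite{FL}. Extensions followed, by Lacey and Terwilleger \cite{LT} to more
parameters, by Lacey, Petermichl, Pipher and Wick \cite{LPPW} to Riesz
transforms, and by Dalenc and Petermichl \cite{DP} to general families of
multipliers.

Volberg later found a gap in the argument of \cite{FL}. Holmes, Treil and
Volberg \cite{HTV} gave a counterexample to a step of that proof, and
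pointed out that it does not decide the statement. The problem is described
as open in the recent papers of Bampouras and Perfekt \cite{BP} and of Li
and Wang \cite{LW}, who obtain a product $\BMO$ symbol when the Hankel
operator is in a Schatten class. Here we decide it.

Let $\vec d=(d_1,\dots,d_t)$ and
$\R^{\vec d}=\R^{d_1}\times\dots\times\R^{d_t}$. Throughout, $T_s$ is a
Fourier multiplier acting in the $s$th variable, whose symbol $\theta_s$ is
homogeneous of degree $0$ and smooth on the unit sphere. We put
$\|\theta_s\|_{C^1}=\sup|\theta_s|+\sup|\nabla\theta_s|$, with the gradient
taken along the sphere and omitted if $d_s=1$. Write
\[
 C_{\vec T}(b)=[T_1,\dots[T_t,M_b]\dots],
\]
where $M_b$ is multiplication by $b$. The main theorem of \cite{DP}
concerns families $\mathcal T_1,\dots,\mathcal T_t$ of such operators. For
each $s$, the symbols of $\mathcal T_s$ are assumed
\begin{itemize}
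\item to separate the points of the sphere,
\item to have no common vanishing tangential derivative at any point,
\item to be closed under complex conjugation, unless the kernels are real.
\end{itemize}
The Riesz transforms are an example. The assertion is that
\begin{equation}\label{e.claim}
 C_1\|b\|_{\BMO}\le\sup_{T_s\in\mathcal T_s}\|C_{\vec T}(b)\|_{2\to2}
 \le C_2\|b\|_{\BMO}
\end{equation}
for some $C_1,C_2>0$ and all $b$ in product $\BMO(\R^{\vec d})$. No proof of
this assertion at full strength can exist, because the first inequality is
false.

\begin{theorem}\label{t.main}
Let $t\ge2$ and let $\vec d$ be arbitrary. There are a constant $c>0$ and
trigonometric polynomials $B_N$ on $\R^{\vec d}$, $N\ge1$, such that
\[
 \|B_N\|_{\BMO}\ge c\sqrt N
 \qquad\text{and}\qquad
 \|C_{\vec T}(B_N)\|_{2\to2}\le 31\,\pi^t\prod_{s=1}^t\|\theta_s\|_{C^1}
\]
for all $T_1,\dots,T_t$. Hence the lower bound in \eqref{e.claim} fails for
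all finite families, and for all families whose symbols are bounded in
$C^1$.
\end{theorem}

The construction takes place on the torus, where it gives the following.

\begin{theorem}\label{t.torus}
For each $N\ge1$ there is an analytic polynomial $b_N$ on $\T^2$ with
$\frac12\le\|b_N\|_2^2\le1$ and $\|b_N\|_1\le2/\sqrt N$, such that
\[
 \Bigl|\int_{\T^2}\overline{b_N}\,fg\Bigr|\le31\,\|f\|_2\|g\|_2
 \qquad\text{for all }f,g\in H^2(\T^2).
\]
\end{theorem}

\begin{corollary}\label{c.nehari}
There is a bounded Hankel form on $H^2(\T^2)\times H^2(\T^2)$ with no symbol
in $L^\infty(\T^2)$. There is a function in the analytic Hardy space
$H^1(\T^2)$ that cannot be written as $\sum_jf_jg_j$ with
$f_j,g_j\in H^2(\T^2)$ and $\sum_j\|f_j\|_2\|g_j\|_2<\infty$.
\end{corollary}

We also prove the lower bound that does hold. For a product of cubes
$Q=Q_1\times\dots\times Q_t$, let $E_{Q_s}$ denote averaging over $Q_s$ in
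the $s$th variable, and set
\[
 \|b\|_{\rec}^2=\sup_Q\frac1{|Q|}\int_Q
 \Bigl|\prod_{s=1}^t(\Id-E_{Q_s})\,b\Bigr|^2 .
\]

\begin{theorem}\label{t.rec}
Let $t\ge1$ and suppose that none of $\theta_1,\dots,\theta_t$ is constant.
Then $\|b\|_{\rec}\le C\|C_{\vec T}(b)\|_{2\to2}$ for all
$b\in L^2_{\mathrm{loc}}(\R^{\vec d})$, with $C$ independent of $b$.
Consequently, for finite families satisfying the conditions above,
\eqref{e.claim} holds if and only if $t=1$.
\end{theorem}

The polynomial $b_N$ is a sum over the $2^N$ leaves of a binary tree. Each
leaf carries an exponential of high frequency, multiplied by one cutoff for
each of its ancestors. The cutoffs behave like fair coins. So $b_N$ is
concentrated on the set where a critical branching process survives $N$
generations, which has measure about $1/N$. This makes the $\BMO$ norm
large. The exponentials have their frequencies in the first quadrant, but
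the cutoffs have the form $\phi(\lambda x-\mu y)$ and oscillate in the
second and fourth. This mismatch keeps the Hankel form bounded.

Several ingredients are borrowed. The overlap pattern is a version of
Carleson's example, and a quadratic recursion like ours appears in Tao's
account of it \cite{T}. Imitating independent variables by lacunary
frequencies is classical, as in Riesz products and in \cite{Bo}. Writing a
multiplier of bounded variation as a superposition of half line projections
is the usual proof of Stechkin's theorem. Theorem~\ref{t.rec} is proved by
Janson's method \cite{Ja}, and we claim no novelty for its inequality; see
\cite{FS,LL} for rectangular lower bounds. To our knowledge, the new points
are the orientation of the cutoffs and the resulting embedding for analytic
functions, Lemma~\ref{l.embed}.

\section{A Short Review of the Product Setting}

\subsection{Product $\BMO$ and Its Predual}

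The product $\BMO$ norm is given by
\[
 \|b\|_{\BMO}^2=\sup_U\frac1{|U|}\sum_{Q\subset U}\sum_{\vec\varepsilon}
 |\langle b,w_Q^{\vec\varepsilon}\rangle|^2 .
\]
Here $U$ runs over open sets of finite measure, $Q$ over products of dyadic
cubes, and $w_Q^{\vec\varepsilon}$ are the product Meyer wavelets. Bounded
functions belong to $\BMO$. We use this norm only through duality.

Fix a smooth function $\chi$, supported in $[\frac58,\frac32]$ and equal to
$1$ on $[\frac34,\frac54]$, with $\sum_{k\in\Z}\chi(2^{-k}r)=1$ for $r>0$.
For $\vec k\in\Z^t$ let $\Delta_{\vec k}$ be the multiplier with symbol
$\prod_s\chi(2^{-k_s}|\xi_s|)$, and put
$Sh=(\sum_{\vec k}|\Delta_{\vec k}h|^2)^{1/2}$. The norm of the product Hardy
space $H^1(\R^{\vec d})$ is equivalent to $\|Sh\|_1$, and its dual is $\BMO$
\cite{CF1,CF2}. We need the following case.

\begin{theorem}[Chang, Fefferman]\label{t.CF}
Let $B\in L^\infty(\R^{\vec d})$. Let $h$ be a Schwartz function whose
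Fourier transform has compact support disjoint from the subspaces
$\{\xi_s=0\}$. Then
\[
 \Bigl|\int B\,\overline h\Bigr|\le C_{\vec d}\,\|B\|_{\BMO}\|Sh\|_1 .
\]
\end{theorem}

\subsection{Hankel Forms}

We give $\T=\R/2\pi\Z$ and $\T^2$ normalized measure. A polynomial means a
trigonometric polynomial. Its frequencies are the points $(m,n)\in\Z^2$
where its Fourier coefficient is nonzero, and $\spec f$ is the set of them.
It is \emph{analytic} if all its frequencies satisfy $m,n\ge0$. We write
$P_E$ for the Fourier projection onto $E\cap\Z^2$. For an analytic
polynomial $b$, let
\[
 \|b\|_{\Han}=\sup\Bigl\{\Bigl|\int\overline b\,fg\Bigr|:
 f,g\text{ analytic polynomials},\ \|f\|_2=\|g\|_2=1\Bigr\}.
\]
This is the operator norm of the matrix $(\hat b(\xi+\eta))$, where $\xi$
and $\eta$ run over $\{0,1,2,\dots\}^2$.

\subsection{On the Upper Bound}

The second inequality in \eqref{e.claim} is not in question. For finite
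families it is proved in \cite{CRW} when $t=1$ and in \cite{LPPW,DO} in
general. We use it only for $t=1$, in the last assertion of
Theorem~\ref{t.rec}.

\section{Symbols Built on a Tree}

In this section $N\ge1$ is fixed, and we construct $b=b_N$.

\subsection{Choice of the Cutoffs and the Frequencies}

Let $\phi$ be the Fej\'er mean of order $\kappa\ge1$ of the indicator of
$(0,\pi)\subset\T$. Then $0\le\phi\le1$ and $\int\phi=\frac12$. Since
$\int\phi^2\to\frac12$ as $\kappa\to\infty$, we can fix $\kappa$ so that
\begin{equation}\label{e.rho}
 1-\frac1{2\sqrt N}\le\rho:=\Bigl(2\int\phi^2\Bigr)^N\le1 .
\end{equation}
Let $q\ge32\kappa$ be a power of $2$.

Let $V$ be the set of words of length at most $N$ in the letters $0$ and
$1$. The empty word is $o$, the length of $v$ is $|v|$, and $L$ is the set
of leaves, that is, of words of length $N$. We write $u\preceq v$ if $u$ is
a prefix of $v$, and $u\prec v$ if it is a proper prefix. A word
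$v\notin L$ has the children $v0$ and $v1$. The parent of $w\ne o$ is
$\hat w$.

List $V$ in dictionary order twice, first with $0$ before $1$ and then with
$1$ before $0$. For each $v\notin L$, the words that begin with $v$ occupy
consecutive places in both lists, as follows:
\begin{equation}\label{e.lists}
\begin{array}{llll}
 \text{first list:}& v,&\text{the words}\succeq v0,&\text{the words}\succeq v1;\\
 \text{second list:}& v,&\text{the words}\succeq v1,&\text{the words}\succeq v0.
\end{array}
\end{equation}
Let $\alpha(v)\ge1$ and $\beta(v)\ge1$ be the places of $v$ in the first and
second list. Define
\[
 \lambda_v=q^{\alpha(v)},\qquad \mu_v=q^{\beta(v)},\qquad
 \phi_v(x,y)=\phi(\lambda_vx-\mu_vy),\qquad A_v=\prod_{u\prec v}\phi_u .
\]
Thus $A_o=1$, $0\le A_v\le1$, and $A_w=A_v\phi_v$ for both children $w$ of
$v$. The symbol is
\begin{equation}\label{e.b}
 b=\sum_{\ell\in L}A_\ell\,e_\ell,\qquad
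 e_\ell(x,y)=e^{i(\lambda_\ell x+\mu_\ell y)} .
\end{equation}

We have $\kappa\sum_{i<a}q^i\le q^a/8$, and the proper prefixes of $v$ come
before $v$ in both lists. Hence
\begin{equation}\label{e.band}
 \spec A_v\subset[-\lambda_v/8,\lambda_v/8]\times[-\mu_v/8,\mu_v/8],
\end{equation}
and so
\begin{equation}\label{e.box}
 \spec(A_\ell e_\ell)\subset
 [\tfrac78\lambda_\ell,\tfrac98\lambda_\ell]\times
 [\tfrac78\mu_\ell,\tfrac98\mu_\ell].
\end{equation}
In particular $b$ is analytic, and the terms of \eqref{e.b} are orthogonal.

The frequencies of $\phi_v$ and of $\phi_v^2$ are integer multiples of
$(\lambda_v,-\mu_v)$. Suppose that $F$ is a polynomial whose frequencies all
satisfy $|m|<\lambda_v$, or all satisfy $|n|<\mu_v$. Then
\begin{equation}\label{e.avg}
 \int F\phi_v=\frac12\int F,\qquad
 \int F\phi_v^2=\int F\cdot\int\phi^2 .
\end{equation}
Removing factors one at a time, in decreasing order of $\lambda_v$, we get
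$\int A_\ell^2=(\int\phi^2)^N$ for $\ell\in L$, and
\begin{equation}\label{e.indep}
 \int\prod_{v\in E}\phi_v=2^{-\#E}\qquad\text{for every }E\subset V.
\end{equation}
It follows that
\begin{equation}\label{e.norms}
 \sum_{\ell\in L}\int A_\ell=1,\qquad
 \|b\|_2^2=\sum_{\ell\in L}\int A_\ell^2=\rho\ge\frac12 .
\end{equation}

\subsection{Concentration on a Small Set}

\begin{lemma}\label{l.small}
Both $b$ and $(\sum_{\ell\in L}A_\ell^2)^{1/2}$ have $L^1$ norm at most
$2/\sqrt N$.
\end{lemma}

\begin{proof}
Define $U_\ell=1$ for $\ell\in L$, and
\[
 U_v=\phi_v\,(U_{v0}+U_{v1}-U_{v0}U_{v1})\qquad(v\notin L).
\]
By induction from the leaves, $0\le U_v\le1$ and
$U_v\ge\phi_v\max(U_{v0},U_{v1})$. Hence $U:=U_o\ge A_\ell$ for every leaf
$\ell$.

Each $U_v$ is a linear combination of products of distinct $\phi_u$ with
$u\succeq v$. By \eqref{e.indep}, its integral is found by replacing every
$\phi_u$ by $\frac12$. So $\int U=\varepsilon_N$, where $\varepsilon_0=1$
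and $\varepsilon_{k+1}=\varepsilon_k-\varepsilon_k^2/2$. Since
$1/\varepsilon_{k+1}\ge1/\varepsilon_k+\frac12$, we have
$\int U^2\le\int U\le2/N$.

Let $F$ be either of the two functions. Then $|F|\le\sum_\ell A_\ell$ and
$\|F\|_2\le1$. By \eqref{e.norms} and \eqref{e.rho},
\begin{align*}
 \int|F|&=\int|F|U+\int|F|(1-U)
 \le\|U\|_2+\sum_{\ell\in L}\int A_\ell(1-A_\ell)\\
 &\le\sqrt{2/N}+1-\rho\le2/\sqrt N. \qedhere
\end{align*}
\end{proof}

\subsection{An Embedding for Analytic Functions}

To each $v\in V$ we attach a rectangle and a cross in the frequency plane:
\begin{align*}
 R_v&=[0,\lambda_v/4)\times[0,\mu_v/4),\\
 Z_v&=\{(m,n):\lambda_v/8\le m\le2\lambda_v\ \text{ or }\
 \mu_v/8\le n\le2\mu_v\}.
\end{align*}
The intervals $[q^i/8,2q^i]$ are disjoint, so each point lies in at most two
crosses. Therefore
\begin{equation}\label{e.cross}
 \sum_{v\in V}\|P_{Z_v}g\|_2^2\le2\|g\|_2^2 .
\end{equation}

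We also need to split $R_w$ along the prefixes of $w$. Put
\[
 I_w=[\lambda_{\hat w}/4,\lambda_w/4),\qquad
 J_w=[\mu_{\hat w}/4,\mu_w/4)\qquad(w\ne o),
\]
and $I_o=J_o=[0,q/4)$. Then $R_w$ is the disjoint union of the rectangles
$I_u\times J_{u'}$ with $u,u'\preceq w$.

\begin{lemma}\label{l.overlap}
Fix $j\ge0$. A point $(m,n)$ belongs to $I_w\times J_u$ for at most two
pairs $u\preceq w$ with $|w|-|u|=j$. The same is true of $I_u\times J_w$.
\end{lemma}

\begin{proof}
By symmetry it is enough to prove the first statement. Let
$(m,n)\in I_w\times J_u$. If $m<q/4$ then $w=u=o$, and we are done.
Otherwise $w\ne o$, and there is a unique word $p$ with
$\lambda_p\le4m<q\lambda_p$. The condition $m\in I_w$ says that
$\alpha(\hat w)\le\alpha(p)<\alpha(w)$. By \eqref{e.lists},
\begin{equation}\label{e.p}
 p=\hat w,\qquad\text{or}\qquad w=\hat w1\ \text{ and }\ p\succeq\hat w0 .
\end{equation}
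In both cases $\hat w\preceq p$. So it suffices to show that $(m,n)$
determines $|u|$. Indeed, it then determines $|w|$, hence $\hat w$, and only
two choices remain for $w$.

If $n<q/4$ then $u=o$. Otherwise $u\ne o$, and the word $r$ with
$\mu_r\le4n<q\mu_r$ satisfies
\begin{equation}\label{e.r}
 r=\hat u,\qquad\text{or}\qquad u=\hat u0\ \text{ and }\ r\succeq\hat u1 .
\end{equation}
Thus $\hat u$ is a common prefix of $p$ and $r$. We claim that it is the
longest one. If $j\ge1$, this holds because $u\preceq\hat w\preceq p$, while
$u$ is not a prefix of $r$. If $j=0$, then $u=w$, and the second
alternatives in \eqref{e.p} and \eqref{e.r} exclude each other. So one of
$p$ and $r$ equals $\hat u$. This proves the claim, and the claim determines
$|u|$.
\end{proof}

The next lemma is the main step.

\begin{lemma}\label{l.embed}
For every analytic polynomial $g$,
\[
 \sum_{\ell\in L}\int A_\ell\,|P_{R_\ell}g|^2\le100\,\|g\|_2^2 .
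\]
\end{lemma}

\begin{proof}
Put $G_v=P_{R_v}g$. Put $D_o=G_o$, and $D_w=G_w-G_{\hat w}$ for $w\ne o$.

\emph{Step 1: a telescoping identity.} Let $w$ be a child of $v$. By
\eqref{e.band}, every frequency of $A_vG_v$ has $m<\lambda_v$ and
$n<\mu_v$. Adding a nonzero integer multiple of $(\lambda_v,-\mu_v)$ makes
one of its coordinates negative. So only the constant term of $\phi_v$
contributes when $\phi_vA_vG_v$ is paired with an analytic polynomial $h$:
\begin{equation}\label{e.key}
 \int A_wG_v\,\overline h=\frac12\int A_vG_v\,\overline h .
\end{equation}
Expand $|G_w|^2=|G_v+D_w|^2$, and use \eqref{e.key} with $h=G_v$ and with
$h=D_w$. This gives
\[
 \int A_w|G_w|^2=\frac12\int A_v|G_v|^2
 +\RE\int A_vG_v\overline{D_w}+\int A_w|D_w|^2 .
\]
Sum over all $w\ne o$. Every $v\notin L$ has two children, so the terms
$\int A_v|G_v|^2$ telescope, and
\begin{equation}\label{e.tele}
 \sum_{\ell\in L}\int A_\ell|G_\ell|^2
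 =\sum_{w\ne o}\RE\int A_{\hat w}G_{\hat w}\overline{D_w}
 +\sum_{w\in V}\int A_w|D_w|^2 .
\end{equation}

\emph{Step 2: the first sum.} Let $v=\hat w$. Consider a frequency
$(m,n)\in R_v$ of $G_v$ and a frequency $(m',n')\in R_w\setminus R_v$ of
$D_w$. By \eqref{e.band}, this pair contributes to
$\int A_vG_v\overline{D_w}$ only if $|m-m'|\le\lambda_v/8$ and
$|n-n'|\le\mu_v/8$. If $m'\ge\lambda_v/4$, this puts $m$ and $m'$ in
$[\lambda_v/8,3\lambda_v/8]$. Otherwise $n'\ge\mu_v/4$, and $n$ and $n'$
lie in $[\mu_v/8,3\mu_v/8]$. In either case both frequencies are in $Z_v$.
Hence
\[
 \Bigl|\int A_vG_v\overline{D_w}\Bigr|
 =\Bigl|\int A_v\,P_{Z_v}G_v\,\overline{P_{Z_v}D_w}\Bigr|
 \le\|P_{Z_v}g\|_2^2 .
\]
By \eqref{e.cross}, the first sum in \eqref{e.tele} is at most
$4\|g\|_2^2$.

\emph{Step 3: the second sum.} We have
\begin{equation}\label{e.split}
 D_w=\sum_{u\preceq w}P_{I_w\times J_u}g+\sum_{u\prec w}P_{I_u\times J_w}g .
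\end{equation}
Let $h$ be one of these terms, and let $j=|w|-|u|$. The frequencies of $h$
all have $0\le n<\mu_u/4$, or all have $0\le m<\lambda_u/4$. By
\eqref{e.band}, we may apply \eqref{e.avg} to $F=A_v|h|^2$ for each of the
$j$ words $v$ with $u\preceq v\prec w$. We obtain
\[
 \int A_w|h|^2=2^{-j}\int A_u|h|^2\le2^{-j}\|h\|_2^2 .
\]
Now fix $j$ and one of the two sums in \eqref{e.split}. By
Lemma~\ref{l.overlap}, the corresponding quantities $\|h\|_2^2$, summed over
$w$, total at most $2\|g\|_2^2$. The triangle inequality in
$\bigoplus_wL^2(A_w)$ gives
\[
 \Bigl(\sum_{w\in V}\int A_w|D_w|^2\Bigr)^{1/2}
 \le2\sum_{j\ge0}2^{-j/2}\sqrt2\,\|g\|_2\le\sqrt{94}\,\|g\|_2 .
\]
So \eqref{e.tele} is at most $98\|g\|_2^2$.
\end{proof}

\subsection{The Hankel Form}

\begin{proof}[Proof of Theorem~\ref{t.torus}]
The $L^2$ and $L^1$ estimates are \eqref{e.norms} and Lemma~\ref{l.small}.
It remains to show that $\|b\|_{\Han}\le31$. Let $f$ and $g$ be analytic
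polynomials of $L^2$ norm $1$. For $\ell\in L$ put
\[
 F_\ell=P_{R_\ell}f,\quad f_\ell=P_{Z_\ell\setminus R_\ell}f,\qquad
 G_\ell=P_{R_\ell}g,\quad g_\ell=P_{Z_\ell\setminus R_\ell}g .
\]
A frequency of $f$ and a frequency of $g$ contribute to
$\int A_\ell\overline{e_\ell}fg$ only if their sum is in the box
\eqref{e.box}. Their coordinates are nonnegative, so both then lie in
$[0,2\lambda_\ell]\times[0,2\mu_\ell]\subset R_\ell\cup Z_\ell$. They cannot
both lie in $R_\ell$. Thus
\[
 \int\overline b\,fg=\sum_{\ell\in L}\int A_\ell\,\overline{e_\ell}\,
 (F_\ell g_\ell+f_\ell G_\ell+f_\ell g_\ell).
\]
Since $A_\ell^2\le A_\ell$, Lemma~\ref{l.embed} bounds
$\sum_\ell\|A_\ell F_\ell\|_2^2$ and $\sum_\ell\|A_\ell G_\ell\|_2^2$ by
$100$. By \eqref{e.cross}, $\sum_\ell\|f_\ell\|_2^2$ and
$\sum_\ell\|g_\ell\|_2^2$ are at most $2$. The Cauchy--Schwarz inequality
gives $|\int\overline b\,fg|\le10\sqrt2+10\sqrt2+2<31$.
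\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.nehari}]
Suppose that $\varphi\in L^\infty$ defines the same Hankel form as $b_N$.
Testing on $f=b_N$ and $g=1$ gives
$\frac12\le\|\varphi\|_\infty\|b_N\|_1$, so
$\|\varphi\|_\infty\ge\sqrt N/4$. The forms themselves have norm at most
$31$. By the open mapping theorem, the map from $L^\infty$ to the Banach
space of bounded Hankel forms is not onto.

Next, if $b_N=\sum_jf_jg_j$, then pairing with $b_N$ gives
$\frac12\le31\sum_j\|f_j\|_2\|g_j\|_2$. So the norm of $b_N$ in the Banach
space of such sums is at least $1/62$, while $\|b_N\|_1\to0$. Again by the
open mapping theorem, the inclusion of this space in $H^1(\T^2)$ is not
onto.
\end{proof}

\section{Lower Bounds for Calder\'on--Zygmund Commutators}

We begin with the estimate that is true. For $E\subset\{1,\dots,t\}$ let
$T_E=\prod_{s\in E}T_s$. For $b\in L^2_{\mathrm{loc}}$ and
$f,g\in C_c^\infty$, the commutator is defined by
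\[
 \langle C_{\vec T}(b)f,g\rangle
 =\sum_E(-1)^{t-\#E}\int b\;T_{E^c}f\;\overline{T_E^*g}.
\]
Each product $T_{E^c}f\,\overline{T_E^*g}$ is bounded and has compact
support, so the integrals converge.

\begin{proof}[Proof of the inequality in Theorem~\ref{t.rec}]
Each $T_s$ is a multiple of the identity plus a principal value convolution
with a kernel $K_s$, smooth away from $0$ and homogeneous of degree $-d_s$
\cite[Chapter III]{St}. As $\theta_s$ is not constant, $K_s\not\equiv0$. By
homogeneity, some cube $z_s+[-1,1]^{d_s}$ contains neither the origin nor a
zero of $K_s$. On the product of these cubes we can write
\[
 \prod_sK_s(u_s)^{-1}=\int e^{iu\cdot\zeta}\,\omega(\zeta)\,d\zeta
\]
with a Schwartz function $\omega$.

Let $Q=\prod_sQ_s$, where $Q_s$ has side $r_s$, and let
$Q'=\prod_s(Q_s-r_sz_s)$. For $x\in Q$ and $y\in Q'$, homogeneity gives
\begin{equation}\label{e.janson}
 \frac1{|Q|}=\prod_sK_s(x_s-y_s)
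 \int\prod_se^{i(x_s-y_s)\cdot\zeta_s/r_s}\,\omega(\zeta)\,d\zeta .
\end{equation}
For test functions supported in $Q'$ and $Q$, the commutator has the kernel
$\delta(x,y)\prod_sK_s(x_s-y_s)$, where
\[
 \delta(x,y)=\sum_E(-1)^{t-\#E}\,b(y_E,x_{E^c}).
\]
Here $(y_E,x_{E^c})$ has $s$th component $y_s$ if $s\in E$, and $x_s$
otherwise. The exponentials in \eqref{e.janson} can be absorbed into the
test functions without changing their norms. So the kernel $\delta/|Q|$
defines an operator from $L^2(Q')$ to $L^2(Q)$ of norm at most
$\|\omega\|_1\|C_{\vec T}(b)\|_{2\to2}$.

This operator sends $\mathbf 1_{Q'}$ to $(-1)^tb$ plus a sum of functions,
each independent of some $x_s$. The orthogonal projection
$\prod_s(\Id-E_{Q_s})$ of $L^2(Q)$ annihilates those functions. Since
$|Q'|=|Q|$, we conclude that
$\|b\|_{\rec}\le\|\omega\|_1\|C_{\vec T}(b)\|_{2\to2}$.
\end{proof}

Now let $t\ge2$, and let $x_{s,1}$ be the first coordinate of
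$x_s\in\R^{d_s}$. We lift an analytic polynomial $b$ on $\T^2$ to
$\R^{\vec d}$ by
\begin{equation}\label{e.lift}
 B(x)=b(x_{1,1},x_{2,1})\prod_{s=3}^te^{ix_{s,1}} .
\end{equation}

\begin{lemma}\label{l.transfer}
We have
$\|C_{\vec T}(B)\|_{2\to2}\le\pi^t\|b\|_{\Han}\prod_s\|\theta_s\|_{C^1}$.
\end{lemma}

\begin{proof}
The commutator is the tensor product of the commutator in the first two
variables and the operators $[T_s,e^{ix_{s,1}}]$, $s\ge3$. The latter have
norm at most $2\sup|\theta_s|$. So we may assume that $t=2$.

Let $\nu_s$ be the first unit vector of $\R^{d_s}$. On the Fourier side,
$C_{\vec T}(B)$ acts separately on each coset
$(\xi_1+\Z\nu_1)\times(\xi_2+\Z\nu_2)$. Put
$\sigma_s(m)=\theta_s(\xi_s+m\nu_s)$. The matrix of the commutator on this
coset, with rows $(m,n)$ and columns $(m',n')$, is
\begin{equation}\label{e.matrix}
 \hat b(m-m',n-n')\,
 \bigl(\sigma_1(m)-\sigma_1(m')\bigr)\bigl(\sigma_2(n)-\sigma_2(n')\bigr).
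\end{equation}
By Plancherel's and Fubini's theorems, it suffices to bound its norm on
$\ell^2(\Z^2)$ for almost every $(\xi_1,\xi_2)$.

Since $b$ is analytic, only entries with $m\ge m'$ and $n\ge n'$ can be
nonzero. Write the two differences as telescoping sums. Then
\eqref{e.matrix} becomes
\[
 \sum_{k,l\in\Z}\bigl(\sigma_1(k)-\sigma_1(k-1)\bigr)
 \bigl(\sigma_2(l)-\sigma_2(l-1)\bigr)\,\Gamma_{k,l},
\]
where $\Gamma_{k,l}$ has the entries
$\hat b(m-m',n-n')\mathbf 1_{m'<k\le m}\mathbf 1_{n'<l\le n}$. Index its
rows by $(m-k,n-l)$ and its columns by $(k-m',l-n')$. Apart from zero rows
and columns, it is then a submatrix of the Hankel matrix of $b$. So
$\|\Gamma_{k,l}\|\le\|b\|_{\Han}$, and \eqref{e.matrix} has norm at most
$\|b\|_{\Han}\Var\sigma_1\Var\sigma_2$, where $\Var$ is total variation.

If $d_s\ge2$, the line $\xi_s+\R\nu_s$ misses the origin for almost every
$\xi_s$. Its radial projection runs once along half a great circle, so
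$\Var\sigma_s\le\pi\sup|\nabla\theta_s|$. If $d_s=1$ and $\xi_s\notin\Z$,
then $\Var\sigma_s=|\theta_s(1)-\theta_s(-1)|$. In both cases
$\Var\sigma_s\le\pi\|\theta_s\|_{C^1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $B_N$ be the lift \eqref{e.lift} of $b_N$. The commutator estimate
follows from Theorem~\ref{t.torus} and Lemma~\ref{l.transfer}.

For the $\BMO$ norm, choose a Schwartz function $\psi\ge0$ on $\R^{\vec d}$
with $\int\psi=1$ and with $\hat\psi$ supported in $\{|\xi|\le\frac18\}$. If
$F$ is continuous and $2\pi$-periodic in every coordinate, then $\int\psi F$
is the mean value of $F$. This is clear for exponentials, and follows in
general by uniform approximation. Put $h_N=\psi B_N$. Then
\[
 \int B_N\overline{h_N}=\|b_N\|_2^2\ge\frac12 .
\]

By \eqref{e.box}, the term of $h_N$ that comes from the leaf $\ell$ has its
Fourier transform supported where
\[
 \frac{|\xi_1|}{\lambda_\ell},\ \frac{|\xi_2|}{\mu_\ell},\
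 |\xi_3|,\dots,|\xi_t|\in[\tfrac34,\tfrac54].
\]
As $\lambda_\ell$ and $\mu_\ell$ are powers of $2$, one of the operators
$\Delta_{\vec k}$ fixes this term and all the others annihilate it.
Different leaves give different $\vec k$. Therefore
\[
 Sh_N(x)=\psi(x)\Bigl(\sum_{\ell\in L}A_\ell(x_{1,1},x_{2,1})^2\Bigr)^{1/2},
\]
and $\|Sh_N\|_1\le2/\sqrt N$ by Lemma~\ref{l.small}. Theorem~\ref{t.CF} now
gives $\|B_N\|_{\BMO}\ge\sqrt N/(4C_{\vec d})$. Since $B_N$ is bounded, it
belongs to $\BMO$ and is an admissible symbol in \eqref{e.claim}.
\end{proof}

The last assertion of Theorem~\ref{t.rec} follows. If $t=1$, then
$\|\cdot\|_{\rec}$ is the usual $\BMO$ norm, and a family that separates
points contains a nonconstant symbol. This gives the lower bound in
\eqref{e.claim}, and the upper bound is that of \cite{CRW}. If $t\ge2$,
Theorem~\ref{t.main} applies.

\section{Concluding Remarks}

\begin{remark}
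The example points to a faulty step in \cite{DP}. The induction in Section~4
of that paper uses an inequality
$\|P|\gamma|^2\|_2\gtrsim\||\gamma|^2\|_2$, where $P$ is the Fourier
projection onto a product of half spaces. It is justified there by the fact
that $|\gamma|^2$ is real. But this only gives symmetry under a simultaneous
change of sign of all the frequency variables. Compare
\cite[Section 10]{HTV}.

For our symbol, every nonzero frequency of $|b_N|^2$ has coordinates of
opposite signs. For the terms $A_\ell^2$, both signs are decided by the
longest prefix $v$ whose factor $\phi_v^2$ contributes a nonzero frequency.
For the cross terms, use \eqref{e.box} and the fact that the two lists put
the leaves in opposite orders. So the projection of $|b_N|^2$ onto the first
quadrant is the constant $\rho\le1$. On the other hand, H\"older's
inequality gives
$\||b_N|^2\|_2\ge\|b_N\|_2^3/\|b_N\|_1\gtrsim\sqrt N$.
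\end{remark}

\begin{remark}
The weak factorization of $H^1(\R^{\vec d})$ stated in \cite{DP} also fails
for $t\ge2$ and finite families. Define $\Pi_{\vec T}$ by
$\langle b,\Pi_{\vec T}(f,g)\rangle=\langle C_{\vec T}(b)f,g\rangle$. If
$h_N=\sum_j\Pi_{\vec T_j}(f_j,g_j)$, then pairing with $B_N$ shows that
$\sum_j\|f_j\|_2\|g_j\|_2\gtrsim1$. Yet $\|h_N\|_{H^1}\lesssim N^{-1/2}$.
\end{remark}

\begin{remark}
Restricting to real symbols does not restore the lower bound. Up to sign,
$C_{\vec T}(\overline{B_N})$ is the adjoint of the commutator of $B_N$ with
$T_1^*,\dots,T_t^*$. So the real and imaginary parts of $B_N$ satisfy the
commutator estimate of Theorem~\ref{t.main}, and one of them has $\BMO$ norm
at least $c\sqrt N/2$.
\end{remark}

\begin{remark}
The identity \eqref{e.key} is where Lemma~\ref{l.embed} depends on
analyticity. It treats the first quadrant differently from the second and
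the fourth. Whether Carleson measures on the bidisk can make a similar
distinction is asked by Chalmoukis and Dayan \cite{CD}. There is no conflict
with the dyadic theorem of Blasco and Pott \cite{BlP}, which characterizes
dyadic product $\BMO$ by commutators with all martingale transforms. The
multipliers in that family do not have uniformly bounded variation, which is
what Lemma~\ref{l.transfer} uses.
\end{remark}

\end{document}
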